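\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled]{algorithm2e}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}{Fact}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zq}{\mathbb{Z}_q}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Recognizing Cayley Graphs Takes More Than\\ Quasi-Polynomial Time Under ETH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is a Cayley graph exactly if its automorphism group has a regular subgroup. Whether this can be tested in polynomial time is a long-standing question. Efficient tests are known for special families, such as circulant graphs, and the automorphism group itself can be computed in quasi-polynomial time.

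We answer the question negatively under the Exponential Time Hypothesis (ETH), and we rule out quasi-polynomial time as well. The lower bound persists when the automorphism group is part of the input. Thus, under ETH, recognizing Cayley graphs is strictly harder than graph isomorphism.

Specifically, we reduce every problem in NP to Cayley graph recognition in time $2^{N^{o(1)}}$, where $N$ is the input length. Under ETH, this gives a lower bound of $\exp\exp\bigl(c(\log\log n)^2/\log\log\log n\bigr)$ for graphs with $n$ vertices, for some $c>0$. Unconditionally, we obtain graphs with more than quasi-polynomially many conjugacy classes of regular subgroups.
\end{abstract}

\section{Introduction}

Cayley graphs supply most of the familiar examples of vertex-transitive graphs. Once such a graph is handed over as an adjacency matrix, however, the group behind it is hidden. The \emph{Cayley graph recognition problem} asks whether a given graph $X$ on $n$ vertices is isomorphic to a Cayley graph of some group. The problem lies in NP. It has polynomial-time solutions for restricted families of groups \cite{EP,NP}, but its complexity in general has remained open.

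By a theorem of Sabidussi \cite{Sab}, we have to decide whether $\Aut(X)$ has a regular subgroup. This suggests an algorithm in three steps.

\emph{Step 1.} Compute generators of $\Aut(X)$. This is equivalent to graph isomorphism \cite{Mat} and takes quasi-polynomial time, that is, time $\exp((\log n)^{O(1)})$ \cite{Bab}. A recent preprint announces the bound $n^{O(\log n)}$ for graph isomorphism \cite{HJ}.

\emph{Step 2.} Check that $\Aut(X)$ is transitive. Given the generators, this is an orbit computation.

\emph{Step 3.} Search for a regular subgroup. Such a subgroup has order $n$ and needs at most $\log_2 n$ generators, so one might hope for quasi-polynomial time again. The difficulty is that these generators have to be picked from a group that can be exponentially large.

\medskip
After Step~1 we hold what Anders, Schweitzer and Soos \cite{ASS} call a \emph{joint graph/group pair}: a graph together with generators of its automorphism group. Their key idea is that the structure of the group can be read from, and written into, a graph. Their \emph{orbit graph} shows that orbits restrict one another only through connections that are not homogeneous. Their \emph{cycle type graph} draws permutations as colored directed cycles, so that the automorphisms of the drawing form the centralizer. These devices speed up several group computations for SAT solving. Can the graph also make Step~3 easy?

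We show that it cannot, by a construction that resembles these devices but builds a group instead of analyzing one. We draw the right regular action of a base group $B$, which confines all automorphisms to its centralizer. We then blow up each element of $B$ into a large fiber, and connect the fibers homogeneously except on selected small quotients. Each selected quotient gives a regular subgroup a choice to make. We arrange that there are far more of these choices than any power of $\log n$, and that they encode a 3-coloring.

\head{Contributions.}
Write $\gamma(n)=(\log\log n)^2/\log\log\log n$. We prove the following.
\begin{enumerate}
\item[\textbf{R1}] A deterministic reduction from 3-colorability to Cayley graph recognition. On graphs with $N$ vertices it takes time $\exp\exp O(\sqrt{\log N\log\log N})=2^{N^{o(1)}}$ (Theorem~\ref{thm:main}).
\item[\textbf{R2}] Cayley graphs cannot be recognized in quasi-polynomial time unless every problem in NP can be solved in time $2^{N^{o(1)}}$. Under ETH, they cannot be recognized in time $\exp\exp(c\gamma(n))$ for some $c>0$. Both statements hold for vertex-transitive graphs, even if the automorphism group and a candidate for the regular group are supplied (Corollary~\ref{cor:hard}).
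\item[\textbf{R3}] Unconditionally, there are graphs with $\exp\exp\Omega(\gamma(n))$ pairwise non-conjugate regular subgroups, all isomorphic to each other (Corollary~\ref{cor:classes}).
\end{enumerate}
To our knowledge, no superpolynomial lower bound for the problem was known under any standard hypothesis. Some hypothesis is needed, since the problem is in NP. Our reduction is not polynomial, and we do not prove NP-completeness.

\section{Preliminaries and Related Work}\label{sec:prelim}

\noindent\textbf{Graphs and Pair Labelings.}
Graphs are finite, simple, undirected and uncolored. Permutations and matrices act from the left. A \emph{pair labeling} of a finite set $\Omega$ is a map $\chi$ on $\Omega\times\Omega$ that is constant on the diagonal. A permutation $\alpha$ of $\Omega$ is an \emph{automorphism} of $\chi$ if $\chi(\alpha\omega,\alpha\omega')=\chi(\omega,\omega')$ for all $\omega,\omega'$. It is a \emph{reversal} if $\chi(\alpha\omega,\alpha\omega')=\chi(\omega',\omega)$ for all $\omega,\omega'$.

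\head{Cayley Graphs.}
Let $H$ be a group and let $S=S^{-1}\subseteq H\setminus\{1\}$. The corresponding \emph{Cayley graph over $H$} has vertex set $H$ and joins $x$ to $xs$ for all $s\in S$. A permutation group is \emph{regular} if it is transitive and its order equals its degree.

\begin{fact}[\cite{Sab}]\label{fact:sab}
A graph is isomorphic to a Cayley graph over $H$ if and only if its automorphism group has a regular subgroup isomorphic to $H$.
\end{fact}

Evdokimov and Ponomarenko \cite{EP} recognize Cayley graphs over cyclic groups in polynomial time. Nedela and Ponomarenko \cite{NP} do so for an abelian group of order $4p$. Recognition is also easy when the edges come labeled with the generators \cite{BFGMR}. On the side of hardness, Lubiw \cite{Lub} showed that finding a fixed-point-free automorphism is NP-complete. That result does not transfer, because every vertex-transitive graph with at least two vertices has such an automorphism.

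The closest precursors of our construction are the examples of Muzychuk \cite{Muz}, Spiga \cite{Spi} and Somlai \cite{Som}, in which one graph has inequivalent Cayley representations over an elementary abelian group. They shift each fiber by a function whose difference in each relevant direction is constant modulo a subspace. We use shifts of this kind too. In Section~\ref{sec:complete} they take values in a nonabelian group, as in the theory of voltage graphs \cite{GT}.

\head{Linear Groups.}
The group $\SL(k,3)$ is generated by elementary matrices, which have order $3$. We also need the following classical properties.

\begin{fact}[see \cite{Ste} for (b)]\label{fact:sl}
Let $k\ge5$ and $B=\SL(k,3)$.
\begin{enumerate}
\item[(a)] The group $B$ is perfect, and every proper normal subgroup of $B$ lies in $\{\pm1\}$.
\item[(b)] The Schur multiplier of $B$ is trivial. Hence, if $M$ is a central subgroup of a finite group $E$ and $E/M\cong B$, then $M$ has a complement in $E$.
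\end{enumerate}
\end{fact}

\head{Hardness.}
ETH \cite{IP} asserts that, for some $\varepsilon>0$, 3-SAT with $m$ variables has no deterministic algorithm with running time $O(2^{\varepsilon m})$. We reduce from the following problem.

\begin{fact}[\cite{GJS}]\label{fact:gjs}
It is NP-complete to decide whether a graph of maximum degree at most $4$ is 3-colorable.
\end{fact}

\section{Computational Setting}\label{sec:setting}

We first put the input and the output of the reduction into convenient forms.

\head{Constraint Systems.}
Let $G$ be a graph of maximum degree at most $4$ with vertex set $W$. The set $\C$ of \emph{constraints} consists of the edges of $G$ and the singletons $\{v\}$ for $v\in W$. Each vertex lies in at most five constraints. Let $\A=\F_2^2$. A \emph{solution} is a family $(c_v)_{v\in W}$ in $\A$ with
\[
\sum_{v\in e}c_v\ne0\qquad\text{for all }e\in\C .
\]
Solutions are exactly the proper colorings of $G$ by the three nonzero elements of $\A$.

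We use the \emph{index set} $I=W\,\dot\cup\,\C$ and put $N=|I|\le4|W|$. For $e\in\C$, let $\bar e\subseteq I$ consist of the vertices in $e$ and the index $e$ itself. We give the vertices \emph{types} $1,\dots,5$ by a greedy proper coloring, and we give all constraints type $6$. The members of each $\bar e$ then have distinct types.

For example, if $G$ is a single edge $e=\{v,w\}$, then the constraints say $c_v\ne0$, $c_w\ne0$ and $c_v+c_w\ne0$, and $\bar e=\{v,w,e\}$.

\head{Pair Labelings to Graphs.}
Let $\chi$ be a pair labeling of a set $\Omega$ with $m\ge2$ points. Rename the labels so that they lie in $\{1,\dots,m^2\}$, and choose a prime $q$ with $6m^2<q\le12m^2$. For $\omega\ne\omega'$ put
\[
T(\omega,\omega')=\{-\chi(\omega',\omega),\,0,\,\chi(\omega,\omega')\}\subseteq\Zq .
\]
The graph $X(\chi)$ has vertex set $\Omega\times\Zq$. We call the sets $\{\omega\}\times\Zq$ its \emph{blocks}. Within a block, $(\omega,i)$ and $(\omega,j)$ are adjacent if $j-i\notin\{0,\pm1\}$. Between blocks, $(\omega,i)$ and $(\omega',j)$ are adjacent if $j-i\in T(\omega,\omega')$. Since $T(\omega',\omega)=-T(\omega,\omega')$, the graph is undirected. It is connected, and $\Aut(\chi)\times\Zq$ acts on it by automorphisms.

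\begin{lemma}\label{lem:graph}
Suppose that $\chi$ has no reversal. Then every automorphism of $X(\chi)$ permutes the blocks and induces an automorphism of $\chi$. Moreover, a regular subgroup of $\Aut(X(\chi))$ induces a regular subgroup of $\Aut(\chi)$.
\end{lemma}

\begin{proof}
Two vertices in the same block have at least $q-6$ common neighbors. Every vertex has $3(m-1)$ neighbors outside its block, so two vertices in different blocks have at most $6(m-1)<q-6$ common neighbors. Hence an automorphism permutes the blocks, say by $\alpha$. Each block is the complement of a cycle, so the automorphism has the form
\[
(\omega,i)\mapsto(\alpha\omega,\;\epsilon_\omega i+t_\omega),\qquad \epsilon_\omega=\pm1 .
\]
Suppose $\epsilon_\omega\ne\epsilon_{\omega'}$. Then the set of edges between the blocks of $\alpha\omega$ and $\alpha\omega'$ is invariant under $(i,j)\mapsto(i+1,j-1)$ as well as $(i,j)\mapsto(i+1,j+1)$. As $q$ is odd, this set is empty or complete. But it is 3-regular. So all $\epsilon_\omega$ equal one sign $\epsilon$, and $T(\alpha\omega,\alpha\omega')$ is a translate of $\epsilon T(\omega,\omega')$.

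The set $T(\omega,\omega')$ cuts the cycle $\Zq$ into three arcs. In cyclic order, their lengths are $\chi(\omega',\omega)$, $\chi(\omega,\omega')$ and a number larger than both. Any translate of the set therefore determines $\chi(\omega,\omega')$. It follows that $\alpha$ is an automorphism if $\epsilon=1$ and a reversal if $\epsilon=-1$. The second case is excluded.

A regular subgroup has order $mq$ and induces a transitive group on $\Omega$. The order of the induced group divides both $mq$ and $m!$. Since $q>m$ is prime, this order is $m$.
\end{proof}

\section{Favorable Group Structures}\label{sec:structures}

We need two things from the base group. It should lift into every regular subgroup, and it should contain many involutions that can be handled independently.

\head{Forced Splitting.}
The first property holds for any large special linear group over $\F_3$.

\begin{lemma}\label{lem:split}
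Let $D\ge3$ and $B=\SL(2D,3)$. If $U$ is a normal subgroup of order $2^D$ in a group $R$ and $R/U\cong B$, then $U$ has a complement in $R$.
\end{lemma}

\begin{proof}
Let $E\le R$ be minimal with $EU=R$, and suppose that $U'=E\cap U$ is nontrivial. Choose $M$ maximal among the normal subgroups of $E$ properly contained in $U'$. Then $U'/M$ is a minimal normal 2-subgroup of $E/M$, so $U'/M\cong\F_2^r$ with $1\le r\le D$.

Conjugation gives a homomorphism from $E/U'\cong B$ to $\GL(r,2)$, a group of order less than $2^{D^2}$. By Fact~\ref{fact:sl}(a), a nontrivial image of $B$ contains a copy of the unitriangular group, which has order $3^{D(2D-1)}>2^{D^2}$. So the homomorphism is trivial, and $U'/M$ is central in $E/M$. By Fact~\ref{fact:sl}(b) it has a complement. The preimage of this complement is a proper subgroup of $E$ that maps onto $B$, contrary to minimality.
\end{proof}

\head{Vectors over Two Fields.}
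The second property comes from the Ramsey construction of Frankl and Wilson \cite{FW}, in the form with two characteristics used by Alon \cite{Alo} and Grolmusz \cite{Gro}, see also \cite{BBR}. The next lemma is a version of these known results. We include a proof for completeness.

\begin{lemma}\label{lem:fw}
There are an integer $d$ with $\log_2N\le d\le\exp O(\sqrt{\log N\log\log N})$ and vectors $\ell_i,u_i\in\F_2^d$ and $\varphi_i,\xi_i\in\F_3^d$, for $i\in I$, such that
\begin{enumerate}
\item[(a)] $\langle\ell_i,u_i\rangle=1$ and $\langle\varphi_i,\xi_i\rangle=1$ for all $i$, and
\item[(b)] $\langle\ell_i,u_j\rangle=0$ or $\langle\varphi_i,\xi_j\rangle=0$ whenever $i\ne j$.
\end{enumerate}
They can be computed in time polynomial in $N+d$.
\end{lemma}

\begin{proof}
Let $w\ge2$ be least with $w^w\ge N$, and identify the indices with distinct words of length $w$ over $w$ letters. Let $\delta(i,j)$ be the Hamming distance. For $p\in\{2,3\}$, let $m_p\le3\sqrt w$ be the least power of $p$ exceeding $\sqrt w$. Define a matrix $M_p$ over $\F_p$ by $M_p(i,j)=1$ if $m_p$ divides $\delta(i,j)$, and $M_p(i,j)=0$ otherwise. Both matrices have ones on the diagonal. For $i\ne j$ we have $0<\delta(i,j)\le w<m_2m_3$, so one of the two entries vanishes.

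By Lucas' theorem, $\binom{\delta}{p^t}$ is congruent modulo $p$ to the digit of $p^t$ in $\delta$. Hence
\[
M_p(i,j)=\prod_{t\,:\,p^t<m_p}\Bigl(1-\tbinom{\delta(i,j)}{p^t}^{p-1}\Bigr)\quad\text{in }\F_p .
\]
Now $\binom{\delta(i,j)}{s}$ is the elementary symmetric polynomial of degree $s$ in the $w$ bits that indicate where $i$ and $j$ differ. So $M_p$ is a multilinear polynomial of degree less than $m_p$ in these bits. There are at most $w^s$ monomials of degree $s$. Each is a matrix with at most $w^s$ distinct rows. Thus
\[
\operatorname{rank}M_p\le\sum_{s<m_p}w^{2s}\le w^{2m_p}\le d:=\lceil w^{6\sqrt w}\rceil .
\]
Factoring $M_2$ and $M_3$ by Gaussian elimination gives the vectors. Finally, $\log_2N\le w\log_2w\le d$, and $w=O(\log N/\log\log N)$ gives the upper bound on $d$.
\end{proof}

Two fields are essential here. Over a single field, the entrywise product of the two matrices would be an identity matrix of rank at most $d^2$, forcing $N\le d^2$.

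From now on we regard the vectors as elements of $\F_2^{6d}$ and $\F_3^{6d}$. We cut the coordinates into six segments of length $d$, and place the vectors of an index of type $s$ in segment $s$. Properties (a) and (b) still hold, and both inner products vanish for indices of different types. For $e\in\C$ and $j\in I$ define
\[
L_e=\sum_{i\in\bar e}\ell_i,\qquad a_j(e)=\langle L_e,u_j\rangle .
\]

\head{Involutions.}
Let $k>6d$ and $B=\SL(k,3)$. The value of $k$ is fixed in Section~\ref{sec:reduction}. We pad $\varphi_i$ and $\xi_i$ with zeros to length $k$. Let $\rho_i$ be the reflection $\eta\mapsto\eta-2\langle\varphi_i,\eta\rangle\xi_i$ followed by negation of the last coordinate. Then $\rho_i$ is an involution in $B$. It negates $\xi_i$ and fixes each $\xi_j$ with $\langle\varphi_i,\xi_j\rangle=0$. If $i$ and $j$ have different types, then $\rho_i$ and $\rho_j$ commute.

For constraints $e$ and vertices $v$ we define
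\begin{align*}
\sigma_e&=\prod_{i\in\bar e}\rho_i,\\
B_v&=\{\,b\in B\mid b\xi_v=\pm\xi_v,\text{ and }b\xi_j=\xi_j\text{ for all }j\ne v\text{ with }\langle\ell_v,u_j\rangle=1\,\}.
\end{align*}
For a nonzero vector $\eta\in\F_3^k$, let $\sgn(\eta)\in\F_2$ be $0$ if the first nonzero entry of $\eta$ is $1$, and $1$ otherwise. For $j\in I$ define
\[
g_j\colon B\to\F_2,\qquad g_j(x)=\sgn(x\xi_j).
\]
Then $g_j(xb)=g_j(x)$ if $b$ fixes $\xi_j$, and $g_j(xb)=g_j(x)+1$ if $b$ negates $\xi_j$.

\begin{lemma}\label{lem:switch}
Let $e\in\C$, $j\in I$, $v\in W$ and $x\in B$. The element $\sigma_e$ has order $2$, and the following hold.
\begin{enumerate}
\item[(a)] If $j\in\bar e$, then $a_j(e)=1$ and $\sigma_e\xi_j=-\xi_j$. Hence $g_j(x\sigma_e)=g_j(x)+1$.
\item[(b)] If $j\notin\bar e$ and $a_j(e)=1$, then $\sigma_e\xi_j=\xi_j$. Hence $g_j(x\sigma_e)=g_j(x)$.
\item[(c)] If $v\in e$, then $\sigma_e\in B_v$.
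\item[(d)] Every homomorphism $B_v\to\A$ takes the same value on all $\sigma_e$ with $v\in e$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most one $i\in\bar e$ has the type of $j$. If there is none, then $a_j(e)=0$. Otherwise $a_j(e)=\langle\ell_i,u_j\rangle$ and $\sigma_e\xi_j=\rho_i\xi_j$. So (a) and (b) follow from Lemma~\ref{lem:fw}. The factors of $\sigma_e$ are commuting involutions, and $\sigma_e\ne1$ by (a).

For (c), let $j\ne v$ satisfy $\langle\ell_v,u_j\rangle=1$. Then $j$ has the type of $v$, so $j\notin\bar e$ and $a_j(e)=1$. Now apply (a) and (b).

For (d), let $B_v^0$ be the stabilizer of $\xi_v$ in $B_v$. It is the pointwise stabilizer in $B$ of a subspace. In a suitable basis it consists of all matrices $\left(\begin{smallmatrix}1&*\\0&M\end{smallmatrix}\right)$ with $\det M=1$, where $1$ is an identity block. It is therefore generated by elements of order $3$, and every homomorphism to $\A$ vanishes on it. If $e$ and $e'$ both contain $v$, then $\sigma_e\sigma_{e'}\in B_v^0$ by (a) and (c).
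\end{proof}

\section{The Reduction}\label{sec:reduction}

We now attach a fiber $Y\times Z$ to each element of $B$. The space $Y$ stores the colors, and the space $Z$ checks the constraints.

\head{Fibers.}
Let $Y=\A^{6d}$. For $v\in W$ and $e\in\C$, define linear maps $Y\to\A$ by
\[
\lambda_v(y)=\sum_{s=1}^{6d}(\ell_v)_s\,y_s,\qquad \lambda_e=\sum_{v\in e}\lambda_v .
\]
Number the constraints by distinct binary strings of length at most $d$, all of the same length. Let $Z_1$ be the space of functions $\C\to\F_2$ spanned by the constant $1$, the binary digits of $e$, and the $6d$ coordinates of $L_e$. Then $\dim Z_1\le7d+1$. The space $Z_1$ contains:
\begin{itemize}
\item every function $a_j$;
\item both coordinates of the function $e\mapsto\lambda_e(y)$, for every $y\in Y$, because $\sum_{v\in e}\ell_v$ is the part of $L_e$ in the first five segments;
\item for any distinct $e,e'\in\C$, a function $s_{e,e'}$ with $s_{e,e'}(e)=1$ and $s_{e,e'}(e')=0$.
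\end{itemize}
Let $Z$ be the span of all pointwise products of at most seven functions from $Z_1$. Write $|Y\times Z|=2^D$, so that
\[
12d\le D\le12d+(7d+1)^7 .
\]
Neither $Y$ nor $Z$ depends on $k$. We set $k=2D$ and $B=\SL(k,3)$.

\head{Labels.}
Let $\Omega=B\times Y\times Z$. For $\omega=(x,y,z)$ and $\omega'=(x',y',z')$, the label $\chi(\omega,\omega')$ is the tuple of the following entries.
\begin{enumerate}
\item[(L1)] The element $b=x^{-1}x'$.
\item[(L2)] For each $v\in W$ with $b\in B_v$, the value $\lambda_v(y+y')$.
\item[(L3)] For each $e\in\C$ with $b=\sigma_e$, the bit $z(e)+z'(e)+g_e(x)$ if $\lambda_e(y+y')=0$, and a blank otherwise.
\end{enumerate}
All diagonal pairs receive the same label, since $\sigma_e\ne1$.

\begin{algorithm}[ht]
\caption{Reduce 3-colorability to Cayley graph recognition.}\label{alg:red}
\KwIn{graph $G$ of maximum degree at most $4$}
\KwOut{graph $X$ that is a Cayley graph if and only if $G$ is 3-colorable}
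compute $\C$, $I$ and the types\;
compute the vectors of Lemma~\ref{lem:fw} and bases of $Y$ and $Z$\;
list the elements of $B=\SL(2D,3)$ and compute all $\sigma_e$, $B_v$ and $g_j$\;
compute $\chi$ on $\Omega=B\times Y\times Z$ from (L1)--(L3)\;
\Return{$X=X(\chi)$}\;
\end{algorithm}

\emph{Description of Algorithm~\ref{alg:red}.}
Entry (L1) draws the right regular action of $B$, and so resembles the cycle type graph of \cite{ASS}. If this were the only entry, any two fibers would be connected homogeneously. Entry (L2) ties the fibers over a coset of $B_v$ together, but only in the four-element quotient given by $\lambda_v$. Entry (L3) orients certain pairs of points: by Lemma~\ref{lem:switch}(a), the bit flips when the two points are exchanged.

\emph{Runtime of Algorithm~\ref{alg:red}.}
We have $N\le2^d$ and $|\Omega|\le3^{k^2}2^D=2^{O(d^{14})}$, and $X$ has at most $12|\Omega|^3$ vertices. Every line can be carried out by enumeration and linear algebra in time $2^{O(d^{14})}$. By Lemma~\ref{lem:fw}, this is $\exp\exp O(\sqrt{\log N\log\log N})$.

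\begin{lemma}\label{lem:basic}
Every automorphism of $\chi$ acts on the first coordinate as left multiplication by an element of $B$. The group $\Aut(\chi)$ is transitive, and $\chi$ has no reversal.
\end{lemma}

\begin{proof}
Let a permutation send points with first coordinates $x,x'$ to points with first coordinates $\tilde x,\tilde x'$. For an automorphism, (L1) gives $\tilde x^{-1}\tilde x'=x^{-1}x'$, so $\tilde xx^{-1}$ is the same for all points.

For a reversal, (L1) gives $\tilde x^{-1}\tilde x'=x'^{-1}x$. Fixing a point with $x=1$ shows that $\tilde x'=x_0x'^{-1}$ for a constant $x_0$. Then $xx'^{-1}=x'^{-1}x$ for all $x,x'$, which is impossible because $B$ is nonabelian.

The translations $(x,y,z)\mapsto(x,y+y_0,z+z_0)$ are automorphisms, and they are transitive on each fiber. For $b\in B$ put
\[
\zeta_b(x)=\sum_{e\in\C}g_e(x)\bigl(g_e(bx)+1\bigr)\,a_e\in Z .
\]
Evaluate $\zeta_b(x)+\zeta_b(x\sigma_e)$ at $e$. By Lemma~\ref{lem:switch}(b), the summands of the constraints other than $e$ contribute $0$. By Lemma~\ref{lem:switch}(a), the summand of $e$ contributes $g_e(x)+g_e(bx)$. Hence $(x,y,z)\mapsto(bx,y,z+\zeta_b(x))$ preserves (L3). It clearly preserves (L1) and (L2), and transitivity follows.
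\end{proof}

\section{Regular Subgroups}

We show that $\Aut(\chi)$ has a regular subgroup if and only if $G$ has a solution.

\subsection{Regular Subgroup to Solution}

The argument rests on the fact that an involution cannot exchange the ends of an oriented pair.

\begin{lemma}\label{lem:sound}
If $\Aut(\chi)$ has a regular subgroup, then $G$ has a solution.
\end{lemma}

\begin{proof}
Let $R$ be a regular subgroup. By Lemma~\ref{lem:basic}, the action on first coordinates is a homomorphism from $R$ onto $B$. Its kernel has order $|\Omega|/|B|=2^D$. By Lemma~\ref{lem:split}, there are automorphisms $\alpha_b\in R$, for $b\in B$, such that $\alpha_b$ multiplies first coordinates by $b$ and $\alpha_b\alpha_{b'}=\alpha_{bb'}$. Let $o=(1,0,0)$ and write
\[
\alpha_x(o)=(x,f(x),\zeta(x)).
\]

The automorphism $\alpha_x$ maps the pair $(o,\alpha_bo)$ to $(\alpha_xo,\alpha_{xb}o)$. For $b\in B_v$, comparing (L2) on these pairs gives
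\[
\lambda_v(f(b))=\lambda_v(f(x))+\lambda_v(f(xb)).
\]
So $\lambda_v\circ f$ restricts to a homomorphism $B_v\to\A$. By Lemma~\ref{lem:switch}(c) and (d), the value $c_v=\lambda_v(f(\sigma_e))$ does not depend on the constraint $e$ containing $v$.

Suppose that $\sum_{v\in e}c_v=0$ for some $e\in\C$. This says $\lambda_e(f(\sigma_e))=0$. Let $o'=\alpha_{\sigma_e}(o)$. The (L3) entry for $e$ is then
\[
\zeta(\sigma_e)(e)+g_e(1)\quad\text{on }(o,o'),\qquad
\zeta(\sigma_e)(e)+g_e(\sigma_e)\quad\text{on }(o',o).
\]
These bits differ by Lemma~\ref{lem:switch}(a). But $\alpha_{\sigma_e}$ is an automorphism of order $2$ that exchanges $o$ and $o'$. This contradiction shows that $(c_v)$ is a solution.
\end{proof}

\subsection{Solution to Regular Subgroup}\label{sec:complete}

For the converse, we turn the fiber into a group. Define a bilinear form on $\A$ by
\[
\beta_0\bigl((r_1,r_2),(r_1',r_2')\bigr)=r_1r_1'+r_1r_2'+r_2r_2' .
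\]
It satisfies $\beta_0(r,r)=1$ for every $r\ne0$. For $y,y'\in Y$, let $\beta(y,y')$ be the function $e\mapsto\beta_0(\lambda_e(y),\lambda_e(y'))$. It lies in $Z$, being a sum of products of two functions from $Z_1$. Since $\beta$ and $\beta_0$ are bilinear, the rules
\[
(y,z)(y',z')=(y+y',\,z+z'+\beta(y,y')),\qquad
(r,s)(r',s')=(r+r',\,s+s'+\beta_0(r,r'))
\]
define a 2-group $P$ on $Y\times Z$ and a group $Q$ on $\A\times\F_2$. The latter is the quaternion group, and its elements $(0,s)$ are central. For each $e\in\C$ we have a homomorphism
\[
\pi_e\colon P\to Q,\qquad \pi_e(y,z)=(\lambda_e(y),z(e)).
\]
The group $P$ depends only on $G$, and not on a solution.

\begin{lemma}\label{lem:shift}
Let $(c_v)$ be a solution and put $\delta_e=\sum_{v\in e}c_v$. There is a map $h=(f,\zeta)\colon B\to P$ such that for all $x\in B$, $v\in W$, $b\in B_v$ and $e\in\C$,
\begin{align}
\lambda_v\bigl(f(x)+f(xb)\bigr)&=\begin{cases}c_v&\text{if }b\xi_v=-\xi_v,\\0&\text{if }b\xi_v=\xi_v,\end{cases}\label{eq:vertex}\\
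\pi_e(h(x))^{-1}\,\pi_e(h(x\sigma_e))&=(\delta_e,\;g_e(x)+1).\label{eq:constraint}
\end{align}
\end{lemma}

\begin{proof}
For $t\in W$, let $c_tu_t\in Y$ be the vector with entries $(u_t)_s\,c_t$. Then $\lambda_v(c_tu_t)=\langle\ell_v,u_t\rangle c_t$. Also $\lambda_e(c_tu_t)=a_t(e)c_t$, because the index $e$ and the vertex $t$ have different types. Put
\[
f(x)=\sum_{t\in W}g_t(x)\,c_tu_t .
\]
If $t\ne v$ and $\langle\ell_v,u_t\rangle=1$, then every $b\in B_v$ fixes $\xi_t$, so $g_t(xb)=g_t(x)$. Thus only $t=v$ contributes to the left side of \eqref{eq:vertex}, and \eqref{eq:vertex} follows. Taking $b=\sigma_e$ and summing over $v\in e$ gives
\begin{equation}\label{eq:step}
\lambda_e(f(x\sigma_e))=\lambda_e(f(x))+\delta_e .
\end{equation}

Let $J_e=\{t\in W\mid a_t(e)=1\text{ and }\beta_0(c_t,\delta_e)=1\}$. By bilinearity,
\begin{equation}\label{eq:cross}
\beta_0\bigl(\lambda_e(f(x)),\delta_e\bigr)=\sum_{t\in J_e}g_t(x).
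\end{equation}
Every $t\in e$ has $a_t(e)=1$. Since $\delta_e\ne0$, we have $\sum_{t\in e}\beta_0(c_t,\delta_e)=\beta_0(\delta_e,\delta_e)=1$. Therefore $|J_e\cap e|$ is odd. This is the only place where we use that $(c_v)$ is a solution.

For $e\in\C$ and $t\in J_e$ define
\[
z_{e,t}=a_e\cdot a_t\cdot\prod_{e'\in\C\,:\ t\in e',\ e'\ne e}s_{e,e'} .
\]
There are at most seven factors, so $z_{e,t}\in Z$. We have $z_{e,t}(e)=1$. If $e'\ne e$ and $z_{e,t}(e')=1$, then $a_e(e')=a_t(e')=1$, and neither $e$ nor $t$ belongs to $\overline{e'}$. In this case Lemma~\ref{lem:switch}(b) shows that $g_e$ and $g_t$ are both invariant under right multiplication by $\sigma_{e'}$. Put
\[
\zeta(x)=\sum_{e\in\C}\ \sum_{t\in J_e}g_e(x)\,g_t(x)\,z_{e,t}.
\]

Fix $e$ and evaluate $\zeta(x)+\zeta(x\sigma_e)$ at $e$. By the previous paragraph, the summands belonging to other constraints contribute $0$. Passing from $x$ to $x\sigma_e$ flips $g_e$. For $t\in J_e\setminus e$ it preserves $g_t$, so the product $g_eg_t$ changes by $g_t(x)$. For $t\in J_e\cap e$ it flips $g_t$ too, so the product changes by $g_t(x)+g_e(x)+1$. As $|J_e\cap e|$ is odd,
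\begin{equation}\label{eq:zeta}
\zeta(x)(e)+\zeta(x\sigma_e)(e)=g_e(x)+1+\sum_{t\in J_e}g_t(x).
\end{equation}
Combining \eqref{eq:step}, \eqref{eq:cross} and \eqref{eq:zeta}, we obtain
\begin{align*}
\pi_e(h(x))\cdot(\delta_e,\,g_e(x)+1)
&=\Bigl(\lambda_e(f(x))+\delta_e,\ \zeta(x)(e)+g_e(x)+1+\sum_{t\in J_e}g_t(x)\Bigr)\\
&=\pi_e(h(x\sigma_e)),
\end{align*}
which is \eqref{eq:constraint}.
\end{proof}

Shifting each fiber by $h$ now reveals a regular group.

\begin{lemma}\label{lem:complete}
Every solution $c$ yields a regular subgroup $R_c\le\Aut(\chi)$ isomorphic to $B\times P$.
\end{lemma}

\begin{proof}
Take $h$ from Lemma~\ref{lem:shift}. Every point of $\Omega=B\times P$ can be written uniquely as
\[
[x,p]:=(x,\;p\,h(x)^{-1}).
\]
We claim that the label of the pair $([x,p],[x',p'])$ depends only on $b=x^{-1}x'$ and $p^{-1}p'$. This is clear for (L1).

For (L2), the sum of the $Y$-components of the two points is $f(x)+f(xb)$ plus the $Y$-component of $p^{-1}p'$. By \eqref{eq:vertex}, its image under $\lambda_v$ does not depend on $x$ when $b\in B_v$.

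For (L3), let $b=\sigma_e$. The entry for $e$ equals a given bit $s$ if and only if
\[
\pi_e\bigl(p'h(x\sigma_e)^{-1}\bigr)=\pi_e\bigl(p\,h(x)^{-1}\bigr)\cdot(0,\,s+g_e(x)).
\]
Multiply by $\pi_e(p)^{-1}$ on the left and by $\pi_e(h(x\sigma_e))$ on the right. The last factor is central, so by \eqref{eq:constraint} the condition becomes
\[
\pi_e(p^{-1}p')=(\delta_e,\,s+1).
\]
The entry is blank if this fails for both values of $s$. This proves the claim.

Consequently, the maps $[x,p]\mapsto[x_0x,p_0p]$ with $(x_0,p_0)\in B\times P$ are automorphisms. They form the regular group $R_c$.
\end{proof}

\section{Lower Bounds}

Together, the lemmas give the main theorem.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that takes a graph $G$ of maximum degree at most $4$ with at most $N$ vertices, and runs in time $\exp\exp O(\sqrt{\log N\log\log N})$. It outputs a connected vertex-transitive graph $X$ and the multiplication table of a group $H$ with the following properties.
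\begin{enumerate}
\item If $G$ is 3-colorable, then $X$ is isomorphic to a Cayley graph over $H$.
\item If $G$ is not 3-colorable, then $X$ is not isomorphic to any Cayley graph.
\end{enumerate}
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:red} and let $H=B\times P\times\Zq$. The running time was bounded in Section~\ref{sec:reduction} in terms of $|I|\le4|W|$, and the table of $H$ can be written within the same bound. The graph $X$ is vertex-transitive by Lemma~\ref{lem:basic}, since $\Aut(\chi)\times\Zq$ acts on it.

If $c$ is a solution, then $R_c\times\Zq\cong H$ is regular on $X$ by Lemma~\ref{lem:complete}, and Fact~\ref{fact:sab} applies. Conversely, suppose that $X$ is a Cayley graph. By Fact~\ref{fact:sab} and Lemmas~\ref{lem:basic} and~\ref{lem:graph}, the group $\Aut(\chi)$ has a regular subgroup. By Lemma~\ref{lem:sound}, the graph $G$ is 3-colorable.
\end{proof}

Let $n$ be the number of vertices of $X$. Then $\log\log n\le C\sqrt{\log N\log\log N}$ for a constant $C\ge1$. The function $t^2/\log t$ is increasing for $t\ge2$. For large $n$ and $N$ it follows that
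\begin{equation}\label{eq:gamma}
\gamma(n)\le2C^2\log N .
\end{equation}

\begin{corollary}\label{cor:hard}
If Cayley graphs can be recognized in quasi-polynomial time, then every language in NP can be decided in time $2^{N^{o(1)}}$ on inputs of length $N$. Under ETH, there is a constant $c>0$ such that Cayley graphs cannot be recognized in time $\exp\exp(c\gamma(n))$.

Both statements remain true if the input is a vertex-transitive graph $X$, together with generators of $\Aut(X)$ and the table of a group $H$, and $X$ is promised to be a Cayley graph either over $H$ or over no group at all.
\end{corollary}

\begin{proof}
By Fact~\ref{fact:gjs}, an instance of an NP language reduces to a coloring instance of polynomial size. This changes only the constant in the bound of Theorem~\ref{thm:main}. Any quasi-polynomial function of $n$ is again $\exp\exp O(\sqrt{\log N\log\log N})=2^{N^{o(1)}}$. This proves the first statement. It also shows that we can afford to compute generators of $\Aut(X)$ by \cite{Bab,Mat}.

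For the second statement, a 3-SAT instance with $m$ variables yields a coloring instance with $N\le m^{K}$ vertices, for a constant $K$. By \eqref{eq:gamma}, an algorithm with running time $\exp\exp(c\gamma(n))$ decides the instance in total time
\[
2^{m^{o(1)}}+\exp\bigl(m^{2cC^2K}\bigr).
\]
For $c=1/(4C^2K)$ this is $2^{o(m)}$, contradicting ETH.
\end{proof}

In particular, under ETH there is no quasi-polynomial Turing reduction from Cayley graph recognition to graph isomorphism. The construction also has a consequence that needs no hypothesis.

\begin{corollary}\label{cor:classes}
For infinitely many $n$, there is a graph on $n$ vertices whose automorphism group has $\exp\exp\Omega(\gamma(n))$ pairwise non-conjugate regular subgroups, all isomorphic to each other.
\end{corollary}

\begin{proof}
Let $G$ have no edges. Then $N=2|W|$, and there are $3^{N/2}$ solutions. We show that $c$ can be recovered from $R_c$ in a way that is invariant under conjugation in $\Aut(\chi)$.

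Since $B$ is perfect and $P$ is solvable, the factor $B$ is the last term of the derived series of $R_c$. Fix $v\in W$ and any point $\omega=[x,p]$. The orbit of $\omega$ under this factor contains exactly one point $\omega'$ for which the (L1) entry of $(\omega,\omega')$ is $\sigma_{\{v\}}$, namely $\omega'=[x\sigma_{\{v\}},p]$. By \eqref{eq:vertex}, the (L2) entry of this pair for $v$ is $c_v$.

Hence the groups $R_c$ are pairwise non-conjugate in $\Aut(\chi)$. By Lemma~\ref{lem:graph}, the groups $R_c\times\Zq$ are pairwise non-conjugate in $\Aut(X)$. The bound follows from \eqref{eq:gamma}.
\end{proof}

\section{Conclusion and Future Work}

Under ETH, the search for a regular subgroup is the hardest step in recognizing Cayley graphs, and a joint graph/group pair does not make it quasi-polynomial. The same holds for the more general problem of deciding whether a transitive permutation group, given by generators, has a regular subgroup.

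It remains open whether Cayley graph recognition is NP-complete. Our bound is governed by Lemma~\ref{lem:fw}, and a larger family of vectors in the same dimension would improve it directly. A polynomial-time reduction would need a different construction, since our graphs have $2^{d^{\Theta(1)}}$ vertices and our dimension $d$ exceeds every power of $\log N$.

Our graphs have large degree, and the groups $H$ are not solvable. We do not know whether the lower bound extends to graphs of bounded degree, or to the recognition of Cayley graphs over abelian groups.

\end{document}
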